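\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\sk}{\mathsf k}
\newcommand{\sd}{\mathsf d}
\newcommand{\se}{\mathsf e}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{\Large\bfseries Large $N$ expansion of the partition function for Coulomb systems with soft and hard walls, without rotational symmetry}
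\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional one-component plasma at $\beta=2$ in a smooth potential with no symmetry. The droplet is connected and is bounded by finitely many analytic curves. Each curve is a soft edge, a wall at the natural edge of the droplet, or a wall cutting into the droplet. We compute the logarithm of the partition function explicitly, with error $O(N^{-1/2+\epsilon})$. This removes the rotational symmetry from the cylinder expansion and the hard wall fluctuation formula of Shen and Forrester. For soft edges it establishes, at $\beta=2$, the form of the expansion predicted by Jancovici--Manificat--Pisani and Zabrodin--Wiegmann. On a cylinder, boundaries of any shape which wind around the axis produce no $\log N$ term, while each hard obstacle inside the droplet contributes $\frac13\log N$. The proof deforms the neighbourhood of each boundary curve to a flat cylinder, and then closes it with a cap.
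\end{abstract}

\section{Introduction}

\subsection{The partition function for large $N$ --- earlier results}

Let $\Omega\subset\C$ be closed, and let $Q,f$ be real functions on $\Omega$. The partition function of the one-component plasma at $\beta=2$, confined to $\Omega$, is
\begin{equation}\label{Z}
Z_N=\frac1{N!}\int_{\Omega^N}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^N e^{f(z_j)-NQ(z_j)}\,d^2z_j .
\end{equation}
The function $f$ generates linear statistics, and the choice $f=-\log|z|$ gives the plasma on a cylinder.

Jancovici, Manificat and Pisani \cite{JMP94} predicted that $\log Z_N$ contains the term $-\frac{\chi}{12}\log N$, where $\chi$ is the Euler characteristic of the droplet. Zabrodin and Wiegmann \cite{ZW06} predicted the constant term for a soft edge. For general potentials and all $\beta$, the expansion is known to order $N$ \cite{LS17}.

When $Q$, $f$ and $\Omega$ are rotationally invariant, \eqref{Z} is a product of one-dimensional integrals. It has then been expanded to the constant term for soft edges \cite{BKS23,ACC} and for hard walls \cite{Ch24,AFLS25,No26}. Our starting point is the paper of Shen and Forrester \cite{SF26}. For an annular droplet with any combination of soft and hard boundaries, they obtain a fluctuation formula for radial statistics (their Theorem 1) and the expansion of the cylinder partition function with error $o(1)$ (their Theorem 2). They raise the question of going beyond radial symmetry.

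Without symmetry, the constant term is known for particular potentials \cite{BSY,By25,BYY26}, on closed surfaces \cite{Kl14}, for a Jordan domain with no potential \cite{JV}, and for a gas on a curve \cite{JW26}; see also \cite{Ro25} for plasmas with holes. Gaussian fluctuations at a soft edge are proved in \cite{RV07,AHM15}, and higher cumulants are studied in \cite{BLS26}. Local edge universality is proved in \cite{HW21} for soft edges and in \cite{CW25} for hard ones. We know of no earlier proof of the expansion to the constant term for a general non-radial potential, with any type of edge.

\subsection{General droplets --- planar geometry}

Let $\mu$ minimise $\iint\log|z-z'|^{-1}d\mu\,d\mu+\int Q\,d\mu$ among probability measures on $\Omega$. Write $I$ for the minimum and $S$ for the support of $\mu$ (the droplet). Let $\check Q(z)=2\int\log|z-z'|\,d\mu(z')+{\rm const}$, normalised so that $\check Q=Q$ on $S$. With $\Delta$ the usual Laplacian, we assume the following.
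\begin{itemize}
\item[(H1)] $S$ is the closure of a bounded connected domain, whose boundary consists of disjoint real-analytic Jordan curves $\Gamma_0$ (the outer one), $\Gamma_1,\dots,\Gamma_g$. The functions $Q,f$ are $C^\infty$ near $S$, and $\rho:=\Delta Q/4\pi>0$ on $S$.
\item[(H2)] Write $d\mu=\rho\one_S\,d^2z+\nu\,ds$, with $ds$ arclength on $\partial S$. Each $\Gamma_i$ has one of three types.
\begin{itemize}
\item \emph{Soft}: $\Omega$ contains a neighbourhood of $\Gamma_i$, and $\nu=0$ on $\Gamma_i$.
\item \emph{Critical}: $\Omega=S$ near $\Gamma_i$, and $\nu=0$ on $\Gamma_i$.
\item \emph{Hard}: $\Omega=S$ near $\Gamma_i$, and $\nu>0$ everywhere on $\Gamma_i$.
\end{itemize}
\item[(H3)] For each neighbourhood $O$ of $S$, the integral $\int_{\Omega\setminus O}e^{f-N(Q-\check Q)}d^2z$ is exponentially small in $N$.
\end{itemize}
Critical and hard curves are both called \emph{walls}. In \cite{SF26} they are the hard walls at the edge of, and inside, the droplet.

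Let $D_i$ be the component of $\hat\C\setminus S$ bounded by $\Gamma_i$. Put $\varsigma_0=1$ and $\varsigma_i=-1$ for $i\ge1$, so that $\chi(S)=\sum_i\varsigma_i$. Let $\partial_n$ be the normal derivative out of $S$, and let $\kappa$ be the curvature, with $\oint_{\Gamma_i}\kappa\,ds=2\pi\varsigma_i$. For $u$ on $\partial S$, let $u^S$ be its bounded harmonic extension to the $D_i$, and put $\Lambda u=-\partial_nu^S$. Thus $\oint_{\Gamma_i}u\Lambda u\,ds=\int_{D_i}|\nabla u^S|^2$. Let $\zeta_i$ map $D_i$ conformally onto the unit disk, with $\zeta_0(\infty)=0$, and put $\omega=|\zeta_i'|$ on $\Gamma_i$. Set
\[
\sigma=\tfrac12\log(\pi N\rho),\qquad \varphi=f-\sigma .
\]
With $\Phi(x)=\log(\frac12\erfc x)$, we use the constants of \cite{AFLS25,SF26}:
\begin{align*}
\gamma^{\rm in}&=-\frac1{\sqrt2}\int_{-\infty}^0\Phi(x)\,dx,&
\gamma^{\rm out}&=-\frac1{\sqrt2}\int_0^\infty\log\big(\sqrt\pi\,xe^{x^2}\erfc x\big)dx,\\
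\beta^{\rm in}&=-\frac16\int_{-\infty}^0(x^2+1)\Phi'(x)\,dx,&
\beta^{\rm out}&=-\frac16\int_0^\infty\big(2x^3+3x+(x^2+1)\Phi'(x)\big)dx .
\end{align*}
The type of $\Gamma_i$ determines two numbers $\gamma_i,\beta_i$ and a function $\tau$ on $\Gamma_i$:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
&\text{soft}&\text{critical}&\text{hard}\\\hline
\gamma_i&0&\gamma^{\rm in}&\gamma^{\rm in}+\gamma^{\rm out}\\
\beta_i&0&\beta^{\rm in}&\beta^{\rm in}+\beta^{\rm out}\\
\tau&0&\log2&\frac12\log(8\pi^2N\nu^2/\rho)
\end{array}
\]

\begin{thm}\label{main}
Assume (H1)--(H3). For every $\epsilon>0$ we have $\log Z_N=\cP_N+O(N^{-1/2+\epsilon})$, where
\begin{equation}\label{P}
\begin{aligned}
\cP_N={}&-N^2I+N\int f\,d\mu-\frac N2\int_S\rho\log\frac{N\rho}{2\pi^2}
+\frac1{8\pi}\int_S|\nabla\varphi|^2-\frac1{24\pi}\int_S|\nabla\sigma|^2\\
&+\sum_{\Gamma_i\ {\rm hard}}\oint_{\Gamma_i}\Big(-N\nu\log\frac{2N\nu}{e}+\frac{\rho}{4\pi\nu}\Big)ds
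+\chi(S)\zeta'(-1)+\sum_{i=0}^g(\mathcal G_i+\mathcal E_i).
\end{aligned}
\end{equation}
Here $\zeta$ is the Riemann zeta function, and
\begin{align*}
\mathcal G_i={}&\frac1{24\pi}\oint_{\Gamma_i}\log\omega\,\big(\Lambda\log\omega+2\varsigma_i\omega\big)\,ds,\\
\mathcal E_i={}&\oint_{\Gamma_i}\bigg[-\gamma_i\sqrt{\frac{N\rho}\pi}+\frac{(\varphi-\tau)\Lambda(\varphi-\tau)}{8\pi}-\frac{\kappa\sigma}{12\pi}+\frac{2\partial_nf-\partial_n\sigma}{16\pi}\\
&\hspace{5cm}-\frac{\tau(\partial_nf+\kappa)}{4\pi}+\frac{\beta_i(\partial_n\sigma+\kappa)}\pi\bigg]ds .
\end{align*}
In particular, the coefficient of $\log N$ is
\begin{equation}\label{logN}
-\frac{\chi(S)}{12}-\frac1{8\pi}\sum_{\Gamma_i\ {\rm hard}}\oint_{\Gamma_i}(\partial_nf+\kappa)\,ds .
\end{equation}
\end{thm}

\begin{proof}
See \S\ref{Sfinal}.
\end{proof}

\begin{remark}
The term $\mathcal G_i$ is the Polyakov--Alvarez functional. For $i\ge1$ it equals $-\frac12\log\det$ of the Dirichlet Laplacian of $D_i$, up to a universal constant, so it does not depend on the choice of $\zeta_i$. With soft edges and $f=0$, Theorem \ref{main} therefore gives the $\log N$ term of \cite{JMP94} and a constant term of the form predicted in \cite{ZW06}, for any number of holes.
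\end{remark}

Subtracting the case $f=0$ gives a fluctuation formula for non-radial test functions, potentials and walls.

\begin{cor}\label{fluct}
Assume (H1)--(H3) with $f=0$. Let $a$ be real, bounded, and smooth near $S$. Then
\begin{align*}
\log\big\langle e^{\sum_ja(z_j)}\big\rangle={}&N\int a\,d\mu+\frac1{8\pi}\oint_{\partial S}\big[(1-2\tau)\partial_na-2a\Lambda(\sigma+\tau)\big]ds-\frac1{4\pi}\int_S\nabla a\cdot\nabla\sigma\\
&+\frac1{8\pi}\Big(\int_S|\nabla a|^2+\oint_{\partial S}a\Lambda a\,ds\Big)+O(N^{-1/2+\epsilon}).
\end{align*}
Hence $\sum_ja(z_j)$ is asymptotically Gaussian, and its limiting variance does not depend on the types of the boundary curves.
\end{cor}

\begin{remark}
Take $f=0$, and let $G$ be an analytic Jordan domain with closure in the interior of $S$. Removing $G$ from $\Omega$ sweeps $\mu|_G$ onto $\partial G$, where the new density is positive by Hopf's lemma. So Theorem \ref{main} expands the logarithm of the probability that $G$ is empty, up to and including the constant term. It contains $\frac13\log N$, whatever the shape of $G$. For general shapes, the leading term was found in \cite{AR17,Ch23}.
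\end{remark}

\subsection{General droplets --- cylinder geometry}

On the cylinder $(X,Y)\in\mathbb R/\mathbb Z\times\mathbb R$, take a potential $Q^{\rm c}(X,Y)$, and put $z=e^{2\pi(Y+iX)}$. The change of variables in \cite{SF26} does not need $Q^{\rm c}$ to be independent of $X$. It gives $Z_N^{\rm c}=(2\pi)^{-N}Z_N$, with $Q=2\pi Q^{\rm c}+\log|z|$ and $f=-\log|z|$. For this $f$, the integral $\oint_{\Gamma_i}(\partial_nf+\kappa)ds$ is $0$ if $\Gamma_i$ winds around the axis, and $2\pi\varsigma_i$ otherwise. Theorem \ref{main} thus yields the following.

\begin{cor}\label{cyl}
Under (H1)--(H3), $\log Z^{\rm c}_N=\cP_N-N\log2\pi+O(N^{-1/2+\epsilon})$. Suppose that the droplet winds around the axis. Its two winding boundary curves contribute no $\log N$ term, whatever their shapes and types. Every other boundary curve contributes $\frac13\log N$ if it is hard, and $\frac1{12}\log N$ otherwise.
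\end{cor}

\begin{remark}
We do not treat $\beta\ne2$, disconnected droplets, non-analytic boundaries, or a curve whose type changes along its length. Nor do we treat the degenerate case of \cite[Theorem 1]{SF26} in which the droplet collapses to a circle.
\end{remark}

\subsection{Organisation of the paper}

The plan is to show that the \emph{defect} $\log Z_N-\cP_N$ is unchanged, up to the stated error, by enough operations to reach a known case. Section \ref{S2} localises the one-point density. Section \ref{S3} analyses it near a boundary curve. Section \ref{S4} deforms the data, with $S$ fixed, until near each $\Gamma_i$ they are rotationally invariant in the coordinate $\zeta_i$. Section \ref{S5} fills in the $D_i$. This shows that the defect is a sum over the boundary curves, and radial examples then show that the sum vanishes. Section \ref{S6} contains checks.

\section{Localisation of the one-point density}\label{S2}

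\subsection{Basic settings}

Fix a small $\epsilon>0$ and put $L=N^{-1/2+\epsilon}$. We write $a\approx b$ if $a-b=O(N^{-1/2+C\epsilon})$ for an absolute constant $C$. A quantity is \emph{negligible}, or $O(N^{-\infty})$, if it is $O(N^{-A})$ for every $A$.

Let $W=e^{f-NQ}\one_\Omega$. For open $U\subset\hat\C$, let $V_U$ be the space of holomorphic functions on $U\cap\C$ with $\|u\|^2=\int_U|u|^2W<\infty$, required to be $O(z^{N-1})$ at infinity if $\infty\in U$. Put
\begin{equation}\label{ext}
K_U(z)=\sup_{u\in V_U}\frac{|u(z)|^2}{\|u\|^2}=\sup_{u\in V_U}\big(2\re u(z)-\|u\|^2\big).
\end{equation}
The one-point density is $\varrho_N=WK_{\hat\C}$, and $Z_N$ is the Gram determinant of $1,z,\dots,z^{N-1}$. If $Q$ and $f$ depend smoothly on $t\in[0,1]$, then
\begin{equation}\label{dlogZ}
\frac d{dt}\log Z_N=\int F\varrho_N,\qquad F=\dot f-N\dot Q .
\end{equation}
A dot always means $\partial_t$ at fixed $z$. All estimates below are uniform in $t$.

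On $D_i$ we use the coordinate $\vartheta$ defined by $\zeta_i=e^{-i\vartheta}$. It extends conformally across $\Gamma_i$, and $D_i$ corresponds to $\im\vartheta<0$. On $\Gamma_i$ we write $\vartheta=\theta$, so $d\theta=\omega\,ds$. We have
\begin{equation}\label{lambda}
\log|d\vartheta/dz|=\varsigma_i\im\vartheta+\lambda_0,
\end{equation}
where $\lambda_0$ is harmonic on all of $D_i$ and equals $\log\omega$ on $\Gamma_i$. The curve $\Gamma_i$ is a geodesic of the metric $|d\vartheta|$, so the normal derivative of \eqref{lambda} is $-\kappa$. That is,
\begin{equation}\label{kappa}
\kappa=\Lambda\log\omega+\varsigma_i\omega .
\end{equation}

\begin{prop}\label{apriori}
Let $U$ be $\hat\C$, a disk in $S$, or the union of $\bar D_i$ with a collar of width of order $L$. Then $K_U(z)\le CN^2e^{N\check Q(z)}$ at all points of $U\cap\C$ at distance at least $1/N$ from $\partial U$.
\end{prop}

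\begin{proof}
The weight varies by a bounded factor on disks in $S$ of radius $O(1/N)$. The mean value inequality therefore gives the bound at points of $S$ whose distance from $\partial S$ is at least a constant times $1/N$. Let $H(\vartheta)$ be the restriction of $\check Q$ to $D_i$. On $\{\im\vartheta<1/N\}$, the function $H(\vartheta-i/N)$ is harmonic and differs from $\check Q$ by $O(1/N)$. Now apply the maximum principle there to the bounded subharmonic function $|u|^2e^{-NH(\vartheta-i/N)}$.
\end{proof}

Just outside a soft edge, $Q-\check Q$ is comparable to the squared distance to $S$. By Proposition \ref{apriori} and (H3), the expected number of particles farther than $L$ from $S$ is negligible. So, up to a negligible error, $\log Z_N$ depends only on $S$, the types, and the restrictions of $Q,f$ to $S$. We call these data a \emph{configuration}.

Conversely, take a probability measure as in (H2) with smooth $\rho>0$ and smooth $\nu$, and take a smooth $f$. They define a configuration: put $Q=\check Q$ on $S$, extend smoothly, and let $\Omega$ be $S$ together with thin collars along the soft edges.

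\subsection{Localisation and the bulk expansion}

We use H\"ormander's estimate \cite{Ho65} in the following form. Let $\phi$ be subharmonic on a plane domain, and let $\Delta\phi\ge4\lambda>0$ near the support of $g$. Then $\bar\partial u=g$ has a solution with $\int|u|^2e^{-\phi}\le\lambda^{-1}\int|g|^2e^{-\phi}$. Note that $W\le Ce^{-N\check Q}$ everywhere, and that the two sides are comparable on $S$. Also, a function holomorphic near infinity and square integrable against $e^{-N\check Q}$ is $O(z^{N-2})$.

\begin{prop}\label{local}
Let $U''\subset U'$ be sets as in Proposition \ref{apriori}. Suppose that a smooth $\lambda:\hat\C\to[0,1]$ vanishes on $U''$ and equals $1$ outside a compact subset of $U'$. Suppose that $\nabla\lambda$ is supported in the interior of $S$, and that $\nabla^j\lambda=O(L^{-j})$ for $j=1,2$. Then
\[
0\le K_{U'}-K_{\hat\C}\le O(N^{-\infty})\,K_{U''}\quad\text{on }U''.
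\]
\end{prop}

\begin{proof}
The lower bound follows by restriction. For the upper bound we twist the weight, as in \cite{BC00}. Fix $z\in U''$, put $K''=K_{U''}(z)$, and let $p\in V_{U'}$ be the reproducing kernel at $z$. Let $h=aN^\epsilon\lambda$, so that $|\nabla h|\le Ca\sqrt N$ and $\Delta h=o(N)$.

Solve $\bar\partial u=p\,\bar\partial e^{2h}$ on $U'\cap\C$ with the weight $\phi=N\check Q+2h$. For small $a>0$ this gives $\|e^{-h}u\|\le\frac12\|e^hp\|$. Since $q=e^{2h}p-u$ lies in $V_{U'}$,
\[
\|e^hp\|^2=q(z)+\langle u,p\rangle\le\tfrac32\sqrt{K''}\,\|e^hp\|+\tfrac12\|e^hp\|^2 .
\]
Hence $\|e^hp\|\le3\sqrt{K''}$.

Let $\eta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ near $1$. Solve $\bar\partial u'=p\,\bar\partial(\eta\circ\lambda)$ on $\C$ with the weight $N\check Q$. Then $\|u'\|\le Ce^{-aN^\epsilon/2}\sqrt{K''}$, and $|u'(z)|\le\sqrt{K''}\|u'\|$. Inserting the polynomial $(\eta\circ\lambda)p-u'$ in the second form of \eqref{ext} gives the claim.
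\end{proof}

A \emph{sphere configuration} is a pair $Q,f\in C^\infty(\C)$, with $\Omega=\C$, such that $Q-2\log|z|$ and $f+2\log|z|$ are smooth at infinity, and $\rho\,d^2z$ is a positive area form on $\hat\C$. Its density is the Bergman function of $\mathcal O(N)\otimes\mathcal O(-1)$. The Tian--Yau--Zelditch expansion, with the coefficients of Lu and Wang \cite{Lu00,Wa05}, \cite[\S4.1]{MM07}, reads in this case
\begin{equation}\label{TYZ}
\varrho_N=B_N+O(N^{-2}\rho),\qquad B_N=N\rho-\frac{\Delta\varphi}{4\pi}-\frac1{96\pi^2N}\Delta\Big(\frac{3\Delta\varphi+\Delta\sigma}\rho\Big).
\end{equation}
It holds uniformly on $\hat\C$ and over compact families of data.

\begin{cor}\label{bulk}
For any configuration, \eqref{TYZ} holds at points of $S$ whose distance from $\partial S$ is at least a constant times $L$.
\end{cor}

\begin{proof}
Cover $S$ by finitely many small disks. On each of them, $\rho$ and $f$ agree with those of some sphere configuration. The two potentials then differ on the disk by a harmonic function, which does not change $WK_{U'}$ for a smaller disk $U'$. Apply Propositions \ref{apriori} and \ref{local} to both configurations, with concentric disks of radius of order $L$. For such disks, their proofs apply unchanged on the sphere.
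\end{proof}

\section{The boundary layer}\label{S3}

\subsection{Mapping to a flat cylinder}

Fix a boundary curve $\Gamma$, oriented with $S$ on its left, and drop the index $i$. Put
\[
c=\frac1{2\pi}\Big(\oint\sqrt\rho\,ds\Big)^2,\qquad m=\oint\nu\,ds ,
\]
and define $x\in\mathbb R/2\pi\mathbb Z$ and multivalued functions $\Theta,\psi$ on $\Gamma$ by
\[
dx=\sqrt{2\pi\rho/c}\,ds,\qquad d\Theta=2\pi\nu\,ds,\qquad d\psi=N\,d\Theta+\tfrac12\partial_nf\,ds .
\]
In this section a prime on a function on $\Gamma$ means $d/dx$. We call a configuration \emph{flat} if $\partial_n\sigma+\kappa=0$ on $\partial S$, and $\Delta\sigma$ and $\Delta f$ vanish there to infinite order.

Call an $N$-dependent function on $\Gamma$ \emph{regular} if, for every $A$ and all large $N$, it is holomorphic within distance $AL$ of $\Gamma$, with each derivative bounded uniformly in $N$. Equivalently, its Fourier coefficients are $O(\mathsf r(|j|))$, where $O(\mathsf r(d))$ stands for
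\[
O\big((1+d)^{-A}e^{-ALd}\big)\quad\text{for every }A .
\]
Truncating the Fourier series in $\theta$ of a smooth function at frequency $1/L$ produces a regular function. It changes every $C^k$ norm on $\Gamma$ by a negligible amount.

We truncate in this way $Q|_\Gamma$, $f|_\Gamma$ and the periodic parts of $x$, $\Theta$ and $\psi-N\Theta$, and keep the same letters. The boundary values of $\sigma,\nu,\tau,\partial_nf$ are then read off from the truncated functions. This commutes with $\partial_t$ and has a negligible effect on all boundary integrals below. Now $x$ extends to a conformal coordinate $w=x+iy$, with $y>0$ in $S$. Regularity is the same notion in $w$ and in $\vartheta$.

Let $H$ be harmonic in $D\cap\C$ with boundary values $Q|_\Gamma$, and with $H-2\log|z|$ bounded at infinity if $\infty\in D$. Write $H=\re\mathcal H$ with $\mathcal H$ holomorphic. Let $\mathcal F$ be the holomorphic continuation from $\Gamma$ of
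\[
\mathcal F=-\tfrac N2\mathcal H+\tfrac12f+i\psi .
\]
Put $J=(-4L,4L)$ at a soft edge and $J=(0,4L)$ at a wall. Define the model weight
\[
W^\flat=|e^{\mathcal F}|^2e^{-Ncy^2}\one_{J}(y).
\]
Let $U=\bar D\cup\{0<y<4L\}$, and let $\varrho^\flat$ be the density $W^\flat K_U$ formed with this weight.

\begin{prop}\label{model}
For $y\in J$ with $y\le2L$, we have $\varrho_N=(1+O(NL^3))\varrho^\flat+O(N^{-\infty})$. Along a flat family, $\varrho_N-\varrho^\flat$ and $F-\partial_t\log W^\flat$ are negligible there.
\end{prop}

\begin{proof}
We have $\log W^\flat=f^\flat-NQ^\flat$. Here $f^\flat$ is harmonic with the Cauchy data of $f$, and $Q^\flat=H+2\im\Theta+cy^2$. Since $\partial_nH-\partial_nQ=4\pi\nu$, the functions $Q^\flat$ and $Q$ have the same Cauchy data. They also have the same Laplacian on $\Gamma$. These statements hold up to negligible errors, so $W/W^\flat=1+O(NL^3)$ for $y\in J$.

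The function $\frac12\log\Delta Q^\flat$ is harmonic, with normal derivative $-\kappa$. In the flat case the Taylor series in $y$ of $\log W$ and $\log W^\flat$ therefore agree to all orders, and so do their $t$-derivatives.

By Proposition \ref{apriori}, the region $y<-4L$ carries a negligible fraction of the norm of any element of $V_U$. The claim now follows from \eqref{ext} and Proposition \ref{local}, with $U'=U$ and $U''=\bar D\cup\{0<y<3L\}$.
\end{proof}

To $p\in V_U$ associate $u$ by $u\,dw=e^{\mathcal F}p\,dz$. This identifies the model space with a subspace $V$ of the Hilbert space
\[
\mathbb H=\Big\{u=\sum_{k\in\alpha+\mathbb Z}u_ke^{ikw}:\ \|u\|^2=2\pi\sum_kd_k|u_k|^2<\infty\Big\},\qquad d_k=\int_Je^{-2ky-Ncy^2}dy,
\]
where $2\pi\alpha=\oint d\psi$. Let $\sk=-i\partial_x$, and let $\sd$ be the diagonal operator with entries $d_k$. Write $\langle G\rangle_k$ for the average of $G(y)$ against $e^{-2ky-Ncy^2}dy/d_k$ on $J$.

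The form $e^{-N\mathcal H/2}p\,dz$ is holomorphic in $D$, apart from a possible simple pole at infinity. So $V$ consists of those $u$ whose restriction to $y=0$ lies in
\[
M=\Big\{e^{f/2+i\psi}\,\theta'\sum_{j\le(\varsigma-1)/2}a_je^{ij\theta}\Big\}\subset L^2(dx).
\]
Let $P$ be the orthogonal projection of $\mathbb H$ onto $V$. Then $\int G\varrho^\flat=\tr(PT_G)$, where $T_G$ is the compression to $\mathbb H$ of multiplication by $G$.

\subsection{The projection $P$}

Put $b=\Theta'$ on a hard curve and $b=1$ otherwise. In all cases $\log b-\tau$ is constant. Let $\Pi$ be the projection of $L^2(dx)$ with range $M$ and kernel $bM^\perp$. Then $b^{-1/2}\Pi b^{1/2}$ is the orthogonal projection onto $b^{-1/2}M$.

To compute it, put $\phi=\varphi-\tau+\log\omega$, and define $\tilde\phi$ by $d\tilde\phi=\Lambda\phi\,ds$. The function $e^{(\phi-i\tilde\phi)/2}$ extends to a zero-free holomorphic function on $D$. Hence $b^{-1/2}M$ is the image of the span of $\{e^{ij\theta}\}_{j\le(\varsigma-1)/2}$ under the unitary map $a\mapsto e^{i\psi+i\tilde\phi/2}\sqrt{\theta'}\,a\circ\theta$. Summing the geometric series and using \eqref{kappa}, we obtain the kernel
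\begin{equation}\label{kernel}
\Pi(x_1,x_2)=\tfrac12\delta(x_1-x_2)+{\rm p.v.}\,\frac{\sqrt{\theta'(x_1)\theta'(x_2)}\;e^{i(\Psi(x_1)-\Psi(x_2))}}{4\pi i\sin\frac12(\theta(x_1)-\theta(x_2))},
\end{equation}
where
\begin{equation}\label{n}
d\Psi=2\pi\fn\,ds-\tfrac i2\,d\tau,\qquad \fn=N\nu+\frac{\partial_nf+\kappa+\Lambda(\varphi-\tau)}{4\pi}.
\end{equation}

Call an operator \emph{regular} if its Fourier matrix is $O(\mathsf r(|j|)\mathsf r(|l|))$. Put $\se=e^{iN\Theta}$ and $\Pi_1=\se^{-1}\Pi\se$. By \eqref{kernel}, the operator $\Pi_1-\one_{\sk\le0}$ is regular, because the poles on the diagonal cancel. It follows that the commutator of $\Pi_1$ with a differential operator with regular coefficients is regular.

On a hard curve, fix $0<b_0<\min b$ and $b_1>\max b$. Otherwise put $b_0=b_1=0$. Define
\begin{gather*}
\cI=[b_0N,b_1N],\qquad \Pi_0=\one_{\sk\le b_0N},\qquad \Pi_\cI=\one_{\dist(\sk,\cI)\le N^\epsilon},\\
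R=\Pi-\Pi_0,\qquad Y=P-\Pi_0 .
\end{gather*}

\begin{prop}\label{proj}
The following estimates hold in the trace norm of $\mathbb H$.
\begin{itemize}
\item[(i)] $(Y-\Pi_\cI Y\Pi_\cI)(1+|\sk|)$ is negligible.
\item[(ii)] Let $\cK$ be regular with $\Pi_1\cK=0$. On a soft or critical curve, $P\cK=O(N^{-1/2})$. On a hard curve,
\[
P\se\cK\se^{-1}=-\frac1N\,\se\,\Pi_1\Big(\sk+\frac c{2b}\Big)b^{-1}\cK\se^{-1}+O(N^{-2}).
\]
\end{itemize}
\end{prop}

\begin{proof}
(i) We first show that
\begin{equation}\label{Rdecay}
R_{kl}=O\big(\mathsf r(\dist(k,\cI))\,\mathsf r(\dist(l,\cI))\big).
\end{equation}
This is clear when $\Theta=0$. On a hard curve, shifting the contour to $y=\pm AL$ shows that the Fourier coefficients of $\se$ satisfy $\hat\se_j=O(\mathsf r(\dist(j,\cI)))$. So $\se\cK\se^{-1}$ obeys the bound \eqref{Rdecay} for every regular $\cK$. Moreover
\[
(\se\one_{\sk\le0}\se^{-1})_{kl}=\sum_{j\le0}\hat\se_{k-j}\overline{\hat\se_{l-j}}=\delta_{kl}-\sum_{j>0}\hat\se_{k-j}\overline{\hat\se_{l-j}} .
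\]
The first form gives the decay in $k$ to the right of $\cI$, and the second gives it to the left. The same holds for $l$, and a geometric mean gives \eqref{Rdecay}.

Now $|\partial_k\log d_k|\le8L$. On the range of $\Pi_\cI$, the $d_k$ are all of order $N^{-1}$ in the hard case and of order $N^{-1/2}$ otherwise. So $R$ is of trace class on $\mathbb H$, and $\Pi=\Pi_0+R$ is a bounded idempotent there. The elements of its range are holomorphic across $y=0$, with values in $M$, so its range is $V$.

Let $\dagger$ denote the adjoint in $\mathbb H$. From $P\Pi=\Pi$ and $P\Pi^\dagger=P$ we obtain the Kerzman--Stein identity \cite{KS78}
\begin{equation}\label{KS}
P-\Pi=P(R^\dagger-R).
\end{equation}
By \eqref{Rdecay} and \eqref{KS}, $Y(1-\Pi_\cI)(1+|\sk|)$ is negligible. Since $Y=Y^\dagger$, (i) follows.

(ii) We have $\langle u,\sd^{-1}g\rangle_{\mathbb H}=\langle u,g\rangle_{L^2}$, and the range of $\se b^{-1}\cK$ lies in $M^\perp$. Therefore
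\begin{equation}\label{kill}
P\sd^{-1}\se\,b^{-1}\cK=0 .
\end{equation}
In the soft and critical cases, $|1-d_0/d_k|\le C|k|N^{-1/2}$ for $|k|\le N^\epsilon$. Hence $P\cK=P(1-d_0\sd^{-1})\cK=O(N^{-1/2})$.

In the hard case, let $\cK_1$ be any regular operator. Up to a negligible error, $\se\cK_1\se^{-1}$ equals its compression by $\Pi_\cI$, so it is $O(1)$. On the range of $\Pi_\cI$, Watson's lemma gives $1/d_k=2k+Nc/k+O(1/N)$. From $\sk\se=\se(Nb+\sk)$ we get $N\se=\sk\se b^{-1}-\se\sk b^{-1}$, which evaluates the term $Nc/k$ to leading order. Thus
\[
\sd^{-1}\se\cK_1\se^{-1}=\se\big(2Nb+2\sk+c/b\big)\cK_1\se^{-1}+O(1/N).
\]
Taking $\cK_1=b^{-1}\cK$ and using \eqref{kill},
\begin{equation}\label{step}
P\se\cK\se^{-1}=-\frac1NP\se\Big(\sk+\frac c{2b}\Big)b^{-1}\cK\se^{-1}+O(N^{-2}).
\end{equation}
In particular the left side is $O(1/N)$. Applying this fact to $(1-\Pi_1)\cK_1$ shows that $P\se\cK_1\se^{-1}=\se\Pi_1\cK_1\se^{-1}+O(1/N)$ for every regular $\cK_1$. Substitution in the right side of \eqref{step} gives (ii).
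\end{proof}

\subsection{The boundary contribution to the variation of $\log Z_N$}

Let $\eta_L(y)=\eta(y/L)$, where $\eta$ is now a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. By \eqref{dlogZ} and Corollary \ref{bulk},
\begin{equation}\label{split}
\frac d{dt}\log Z_N=\int_SFB_N+\sum_i\mathcal T_i+O(1/N),\qquad \mathcal T=\int_{y\in J}\eta_LF\,(\varrho_N-B_N\one_S).
\end{equation}
We evaluate $\mathcal T$ for two kinds of smooth family. In both, $S$ and the types are fixed.
\begin{itemize}
\item \emph{First kind.} $\dot Q=O(y^3)$ at every boundary curve, $\dot f=O(y^2)$ at walls, and $\dot f=O(y)$ at soft edges.
\item \emph{Second kind.} All members are flat, and $c$, $m$ and $\oint\partial_nf\,ds$ are constant on every boundary curve.
\end{itemize}

\begin{prop}\label{T1}
For a family of the first kind,
\[
\mathcal T_i\approx\Big(\frac{\beta_i}\pi-\frac1{16\pi}\Big)\oint\partial_n\dot\sigma\,ds+\frac1{8\pi}\oint\partial_n\dot f\,ds .
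\]
\end{prop}

\begin{proof}
Write $F=r_1(x)y-Nq_3(x)y^3+O(y^2+Ny^4)$, with $r_1=0$ at walls. As $-1\le Y\le1$, Proposition \ref{proj}(i) gives
\[
|\tr(YT_G)|\le\sum_{\dist(k,\cI)\le N^\epsilon}\langle\sup\nolimits_x|F|\rangle_k+O(N^{-\infty})
\]
for $G=\eta_LF$ and for $G=\eta_L|F|$. On a hard curve the sum has $O(N)$ terms of size $O(N^{-2})$. Otherwise it has $O(N^\epsilon)$ terms of size $O(N^{-1/2})$. So $P$ may be replaced by $\Pi_0$.

We have $\sum_{k\le b_0N}\langle\eta_L|y|^j\rangle_k=O(NL^{j+1})$ for $j\ge2$, and also for $j=1$ at a soft edge. In particular $\int\eta_L|F|\varrho^\flat=O(N^{4\epsilon})$, so Proposition \ref{model} lets us replace $\varrho_N$ by $\varrho^\flat$. In the layer, $B_N\,d^2z=\frac{Nc}{2\pi}(1+O(L))\,dx\,dy$. Hence
\[
\mathcal T\approx\frac{S_1}{2\pi}\int r_1\,dx-\frac{NS_3}{2\pi}\int q_3\,dx,\qquad S_j=\sum_{k\le b_0N}\langle\eta_Ly^j\rangle_k-Nc\int_0^\infty\eta_Ly^j\,dy ,
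\]
where the first term is present only at a soft edge.

Put $s=y\sqrt{Nc}$ and $\xi=k/\sqrt{Nc}$. Let $p_\xi(s)$ be the probability density proportional to $e^{-2\xi s-s^2}$, on $\mathbb R$ at a soft edge and on $(0,\infty)$ at a wall. The sum in $S_j$ is a Riemann sum of mesh $O(N^{-1/2})$. Its integrand has total variation $O(N^{C\epsilon})$, because $\partial_\xi p_\xi=-2(s-\int sp_\xi)p_\xi$. So
\[
(Nc)^{(j-1)/2}S_j\approx M_j:=\int s^j\Big(\int_{-\infty}^{\xi_*}p_\xi(s)\,d\xi-\one_{s>0}\Big)ds,
\]
with $\xi_*=\infty$ on a hard curve and $\xi_*=0$ otherwise.

At a soft edge, the inner integral is the distribution function of a centred Gaussian of variance $\frac12$. So $M_1=-\frac14$ and $M_3=-\frac3{16}$. The third moment of $p_\xi$ is $-\xi^3-\frac32\xi$ at a soft edge, and $-\xi^3-\frac32\xi-\frac12(\xi^2+1)\Phi'(\xi)$ at a wall. Hence $M_3=3\beta_i-\frac3{16}$ in all cases. It remains to note that $r_1\,dx=-\partial_n\dot f\,ds$ and $q_3\,dx=-\frac{2c}3\partial_n\dot\sigma\,ds$.
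\end{proof}

\begin{prop}\label{T2}
For a family of the second kind,
\begin{equation}\label{T2eq}
\mathcal T\approx\oint\Big[-N\dot Q\Big(\fn+\frac{\Lambda\tau}{4\pi}\Big)+(\dot\varphi-\dot\tau)\fn-\tau\Big(N\dot\nu+\frac{\partial_n\dot f}{4\pi}\Big)\Big]ds+\frac d{dt}\oint\frac{\rho}{4\pi\nu}\,ds,
\end{equation}
where the last term is present only on a hard curve.
\end{prop}

\begin{proof}
Let $v=\dot w$, regarded as a function of $w$. It is periodic, and on $\Gamma$ it is real with $v'=\dot\sigma$. The function $\dot{\mathcal F}$ is also periodic, since $\oint d\psi$ is constant. By Proposition \ref{model} we may replace $\varrho_N$ by $\varrho^\flat$, and $F$ by $2\re(\dot{\mathcal F}+iNcyv)$. The average $\bar F$ of this function over $x$ does not depend on $y$. We split $P=\Pi_0+R+(P-\Pi)$.

\emph{The term $\Pi_0$.} Let $k_F-\frac12$ be the largest index kept by $\Pi_0$. With a negligible total error, $\langle\eta_L\rangle_k$ is the average of $\eta_L$ against the full Gaussian of variance $1/(2Nc)$ centred at $-k/(Nc)$. The $j$th derivative of this average in $k$ is $O((NL)^{-j})$, and for $j\ge1$ it is negligible at $k_F$. The Euler--Maclaurin formula gives
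\[
\sum_{k\le b_0N}\langle\eta_L\rangle_k=Nc\int_0^\infty\eta_L\,dy+k_F+O(N^{-\infty}).
\]
By flatness, $B_N\,d^2z=\frac{Nc}{2\pi}dx\,dy$ in the layer, up to a negligible error. Therefore
\begin{equation}\label{Ta}
\mathcal T=k_F\bar F+\tr(YT_{\eta_LF})+O(N^{-\infty}).
\end{equation}

\emph{Reduction to a differential operator.} For holomorphic periodic $h$, the operator $T_{G(y)h}$ is multiplication by $h$ followed by the diagonal operator $\langle G\rangle_k$. On the range of $\Pi_\cI$ we have, up to negligible errors, $\langle\eta_L\rangle_k=1$ and
\[
\langle2Ncy\,\eta_L\rangle_k=-2k\quad\text{(soft edge)},\qquad \langle2Ncy\,\eta_L\rangle_k=-2k+1/d_k\quad\text{(wall)}.
\]
The operator $\sd^{-1}v$ is symmetric on $\mathbb H$, so $i\sd^{-1}v$ does not contribute to the real part of the trace. By Proposition \ref{proj}(i), $\tr(YT_{\eta_LF})=2\re\tr(Y\mathcal A)+O(N^{-\infty})$, where
\[
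\mathcal A=\dot{\mathcal F}-\partial_x\circ v=-\tfrac N2\dot{\mathcal H}+\tfrac12\dot\varphi+i\dot\psi-\tfrac12(v\partial_x+\partial_x\circ v).
\]

\emph{The term $R$.} The kernel of $\Pi_0$ is \eqref{kernel} with $\theta=x$ and $\Psi=k_Fx$. Hence
\[
R\big(x+\tfrac\xi2,x-\tfrac\xi2\big)=\frac{\Psi'-k_F}{2\pi}+\frac{i\xi}{4\pi}\big((\Psi')^2+\text{a real function of }x\big)+O(\xi^2).
\]
For a smooth kernel written in these variables, the trace against $\frac12(v\partial_x+\partial_x\circ v)$ is the integral of $v$ times the $\xi$-derivative at $\xi=0$. By \eqref{n}, the last term of $\mathcal A$ thus contributes $-\oint v\tau'\fn\,ds$ to $2\re\tr(R\mathcal A)$. The other terms of $\mathcal A$ are integrated against the diagonal of $R$. In the terms containing $d\tau$ we integrate by parts, using $d\im\dot{\mathcal H}=-\Lambda\dot Q\,ds$ on $\Gamma$. Since also $\int\dot\sigma\,dx=0$, the result is
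\begin{equation}\label{Tb}
2\re\tr(R\mathcal A)=-k_F\bar F+\oint\Big[-N\dot Q\Big(\fn+\frac{\Lambda\tau}{4\pi}\Big)+(\dot\varphi-v\tau')\fn-\tau\Big(N\dot\nu+\frac{\partial_n\dot f}{4\pi}\Big)\Big]ds .
\end{equation}

\emph{The term $P-\Pi$.} We have $P-\Pi=\Pi P(1-\Pi)$. So $\tr((P-\Pi)\mathcal A)=\tr(P(1-\Pi)\mathcal A\Pi)$. Multiplication by $\dot{\mathcal H}$ preserves $M$, so that part of $\mathcal A$ drops out exactly. On a soft or critical curve, $(1-\Pi)\mathcal A\Pi$ is then regular, and the trace is $O(N^{-1/2})$ by Proposition \ref{proj}(ii). As $\tau$ is constant, \eqref{T2eq} follows in these cases.

On a hard curve, conjugating the rest of $\mathcal A$ by $\se$ gives $iNg$ plus an operator with regular coefficients, where $g=\dot\Theta-vb$. Put
\[
\Pi_2=b^{-1/2}\Pi_1b^{1/2},\qquad E=\tfrac12(b^{-1}\sk+\sk b^{-1})+\frac c{2b^2}.
\]
Both are symmetric in $L^2(dx)$. Proposition \ref{proj}(ii) gives
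\[
\tr((P-\Pi)\mathcal A)=-i\tr\big(\Pi_2E(1-\Pi_2)g\Pi_2\big)+O(1/N).
\]
Twice the real part of the main term is $-i\tr([g,\Pi_2]E)$. By \eqref{kernel}, the kernel of $[g,\Pi_2]$ at $(x+\frac\xi2,x-\frac\xi2)$ is
\[
\frac{g'}{2\pi i}\big(1+i\xi(\re\Psi'-Nb)\big)+O(\xi^2).
\]
Also $g'=b(\dot\tau-v\tau')$ is the $t$-derivative of $b$ at fixed $x$, and $\int g'dx=0$. Finally $c\,dx/b=\rho\,ds/\nu$. Hence
\begin{equation}\label{Tc}
\begin{aligned}
2\re\tr((P-\Pi)\mathcal A)&\approx-\frac1{2\pi}\int g'\Big(\frac{\re\Psi'}b+\frac c{2b^2}\Big)dx\\
&=-\oint(\dot\tau-v\tau')\fn\,ds+\frac d{dt}\oint\frac\rho{4\pi\nu}\,ds .
\end{aligned}
\end{equation}
Combining \eqref{Ta}, \eqref{Tb} and \eqref{Tc} gives \eqref{T2eq}.
\end{proof}

\section{Deformation of the configuration}\label{S4}

\begin{prop}\label{invar}
Along a family of either kind, $\frac d{dt}(\log Z_N-\cP_N)\approx0$.
\end{prop}

\begin{proof}
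In both cases every $c$ and every $m$ is constant. So the $\sqrt N$ terms and the mass $\int_S\rho$ are constant. Let $\cP'$ consist of the first line of \eqref{P}, the terms $-N\oint\nu\log(2N\nu/e)\,ds$, and the terms $-\frac1{12\pi}\oint\kappa\sigma\,ds$. Since $\dot I=\int\dot Q\,d\mu$,
\begin{align*}
\dot\cP'={}&N\int F\,d\mu+N\int_S\varphi\dot\rho+N\oint_{\partial S}(\varphi-\tau)\dot\nu\,ds\\
&+\frac1{4\pi}\int_S\nabla\varphi\cdot\nabla\dot\varphi-\frac1{12\pi}\int_S\nabla\sigma\cdot\nabla\dot\sigma-\frac1{12\pi}\oint_{\partial S}\kappa\dot\sigma\,ds .
\end{align*}
We apply Green's formula, using $\Delta\dot Q=4\pi\dot\rho=8\pi\rho\dot\sigma$ in $S$ and $\partial_n\dot Q=-\Lambda\dot Q-4\pi\dot\nu$ on $\partial S$. The last term of $B_N$ contributes $\frac1{12\pi}\int_S\dot\sigma(3\Delta\varphi+\Delta\sigma)+O(1/N)$ to $\int_SFB_N$. It produces no boundary term, because either $\dot Q$ or $3\Delta\varphi+\Delta\sigma$ vanishes on $\partial S$ together with its gradient. We obtain
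\begin{equation}\label{dP}
\begin{aligned}
\dot\cP'=\int_SFB_N+\oint_{\partial S}\Big[&-N\dot Q\Big(N\nu+\frac{\partial_n\varphi+\Lambda\varphi}{4\pi}\Big)+N(\dot f\nu-\tau\dot\nu)\\
&+\frac{\dot\varphi\,\partial_n\varphi}{4\pi}-\frac{\dot\sigma(\partial_n\sigma+\kappa)}{12\pi}\Big]ds+O(1/N).
\end{aligned}
\end{equation}

For a family of the first kind, the boundary integral vanishes. The derivative of $\cP_N-\cP'$ is then the sum over $i$ of the expressions in Proposition \ref{T1}.

For a family of the second kind, $\partial_n\sigma+\kappa=0$ and $\partial_n\varphi=\partial_nf+\kappa$. Each curve contributes to the derivative of $\cP_N-\cP'$ the amount
\[
\oint\Big[(\dot\varphi-\dot\tau)(\fn-N\nu)-\frac{\tau\,\partial_n\dot f}{4\pi}\Big]ds+\frac d{dt}\oint\frac\rho{4\pi\nu}\,ds,
\]
with the last term only on a hard curve. Since $\oint(\dot\varphi-\dot\tau)\nu\,ds=\oint\dot f\nu\,ds$, adding this to the boundary term of \eqref{dP} gives the right side of \eqref{T2eq}. In both cases the claim follows from \eqref{split}.
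\end{proof}

From now on $y=\im\vartheta$, and no truncation is made. Call a boundary curve \emph{standard} if, in a fixed neighbourhood of it,
\begin{equation}\label{std}
Q=H+2my+cy^2,\qquad f=f_1y ,
\end{equation}
where $H=\check Q|_D$ continues harmonically across the curve. The \emph{data} of an arbitrary boundary curve are
\[
\fd=(\varsigma,\ \text{type},\ c,\ m,\ f_1),\qquad f_1=-\frac1{2\pi}\oint\partial_nf\,ds .
\]

\begin{prop}\label{deform}
Every configuration can be joined, by a family of the first kind followed by one of the second kind, to a configuration with standard boundary curves and the same data.
\end{prop}

\begin{proof}
Solve Cauchy problems as formal power series normal to $\partial S$, and apply Borel's lemma. This gives smooth functions $\sigma^*$ and $f^*$, with Cauchy data $(\sigma,-\kappa)$ and $(f,\partial_nf)$, whose Laplacians vanish to infinite order on $\partial S$. It also gives $Q^*$, with the Cauchy data of $Q$, such that $\frac12\log(N\Delta Q^*/4)$ agrees with $\sigma^*$ to infinite order. Then $Q^*-Q=O(y^3)$ and $f^*-f=O(y^2)$. Near each curve put
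\[
Q_t=Q+t\,\eta(y/\delta)(Q^*-Q),\qquad f_t=f+t\,\eta(y/\delta)(f^*-f).
\]
Here $\Delta Q_t=\Delta Q+O(\delta)$ is positive for small $\delta$. This is a family of the first kind, and it ends at a flat configuration.

Now start from a flat configuration. Near each curve put
\[
\sigma_t=(1-t)\sigma+t\log|d\vartheta/dz|+a_t,\quad \nu_t=(1-t)\nu+\frac{tm\omega}{2\pi},\quad f_t=(1-t)f+tf_1y,
\]
with the constant $a_t$ chosen to keep $c$ fixed. Flatness is preserved. Using a partition of unity with thin collars, join $f_t$ to $f$, and join $\rho_t$ to the constant multiple of $\rho$ which keeps the total mass equal to $1$. The potentials of the resulting measures are smooth on $S$ and in $t$. They give a family of the second kind. At $t=1$, the function $\check Q-(2my+cy^2)\one_{y>0}$ has zero distributional Laplacian near the curve, which gives \eqref{std}.
\end{proof}

\section{Capping the boundary and the proof of Theorem \ref{main}}\label{S5}

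\subsection{Comparison with the sphere}

For a sphere configuration, let $\hat\cP_N$ be the first line of \eqref{P} with $S=\C$, where $\int|\nabla\sigma|^2$ is understood as
\begin{equation}\label{ren}
\lim_{r\to\infty}\Big(\int_{|z|<r}|\nabla\sigma|^2+8\pi(\sigma(r)+\log r)\Big).
\end{equation}
The function $\varphi$ is smooth at infinity, and the variation of \eqref{ren} is $-2\int\dot\sigma\Delta\sigma$. So \eqref{dP} holds for $\hat\cP_N$ with no boundary term. Any two sphere configurations are joined by a linear path. Integrating \eqref{TYZ} along it, as in \cite{Kl14}, shows that
\begin{equation}\label{sphere}
\log\hat Z_N-\hat\cP_N=C_N+O(1/N),
\end{equation}
where $\hat Z_N$ is the partition function and the sequence $C_N$ is the same for all sphere configurations.

Take a configuration with standard boundary curves, and choose $\delta$ so that \eqref{std} holds for $|y|\le\delta$. Let $\Omega$ end at $y=-\delta$ at soft edges. For each curve let $U=\bar D\cup\{0<y<\delta\}$. To \emph{cap} the curve, allow particles in all of $U$, and there replace $Q,f$ by $H+\hat q(y)$ and $\hat f(y)$. We require that these agree with \eqref{std} for $y\ge\delta/2$. We also require that $\hat q$ and $\hat f-(1+\varsigma)y$ be smooth functions of $e^{-i\vartheta}$, with $\hat q$ strictly subharmonic.

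Such a $\hat q$ is obtained by spreading the mass of $\{y\le\delta/2\}$ smoothly over that disk. Capping every curve gives a sphere configuration. Only finitely many configurations enter any comparison below, so we may fix one $\delta$, and one cap for each $\fd$.

\begin{prop}\label{cap}
There are numbers $e_N(\fd)$, depending only on the data and the chosen cap, such that
\begin{equation}\label{add}
\log Z_N-\cP_N\approx C_N+\sum_ie_N(\fd_i).
\end{equation}
\end{prop}

\begin{proof}
By Propositions \ref{invar} and \ref{deform} we may assume that all curves are standard. By \eqref{sphere}, it suffices to show that capping a curve changes $\log Z_N$ and $\cP_N$ by amounts that depend only on its data.

\emph{The partition function.} Before and after capping, the weight in $U$ is $e^{-NH}$ times a function of $y$, and $\check Q-H$ is a convex function $\check q(y)$. For a polynomial $p$ of degree less than $N$, write
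\[
e^{-N\mathcal H/2}p\,dz=\sum_{j\le j_0}a_je^{ij\vartheta}d\vartheta,\qquad j_0=(\varsigma-1)/2 .
\]
Its squared norm on $U$ is $\sum h_j|a_j|^2$ before capping and $\sum\hat h_j|a_j|^2$ after. The numbers $h_j,\hat h_j$ depend only on the data.

Choose an integer $K$ with $2K=N\check q'(y_K)$ and $y_K=\frac34\delta+O(1/N)$. Let $V'$ be the subspace on which $a_j=0$ for $j\ge-K$. By convexity, a mode with $j<-K$ has an exponentially small fraction of its mass in $y\le\delta/2$. So the two norms on $V'$ agree up to an exponentially small relative error.

Conversely, let $a_j$ be prescribed for $-K\le j\le j_0$. These modes have an exponentially small fraction of their mass in $\frac78\delta<y<\delta$. Cut their sum off in that region and correct it by H\"ormander's estimate. For the weight use $N\check Q$, with $\check q$ replaced for $y<y_K$ by its tangent line at $y_K$. This weight is subharmonic and at most $N\check Q$. It forces the correction to have $a_j=0$ for $j\ge-K$.

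Thus $(a_j)_{j\ge-K}$ are coordinates on the quotient by $V'$. The squared quotient norm is $\sum_{j\ge-K}h_j|a_j|^2$, up to an exponentially small relative error, and likewise after capping. A Gram determinant is the product of those of a subspace and of the quotient, up to a factor that depends only on the bases. So capping changes $\log Z_N$ by $\sum_{j=-K}^{j_0}\log(\hat h_j/h_j)+O(N^{-\infty})$.

\emph{The functional.} Call a quantity \emph{radial} if it depends only on the data and the cap. The change in $I$ is one half of the integral of the change in $\check Q$ against the sum of the two measures, so it is radial.

By \eqref{lambda}, before and after capping, $\sigma-\lambda_0$ and $\varphi+\lambda_0$ are functions of $y$ in $U$. On a hard curve $\log\nu-\lambda_0$ is constant, and on every curve $\tau$ is constant. The harmonic function $\lambda_0$ has the same mean on all circles $y={\rm const}$, and the mass of $U$ is unchanged. So the terms of order $N$ change by a radial amount. For the same reason, $\nabla\lambda_0$ is orthogonal to gradients of functions of $y$.

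Modulo radial terms, the remaining contribution of $U$ before capping is therefore
\[
\Big(\frac1{8\pi}-\frac1{24\pi}\Big)\int_{U\cap S}|\nabla\lambda_0|^2+\frac1{8\pi}\int_D|\nabla\lambda_0|^2-\frac1{12\pi}\oint\kappa\lambda_0\,ds+\mathcal G=\frac1{12\pi}\int_U|\nabla\lambda_0|^2 ,
\]
where we used \eqref{kappa}. After capping, the two Dirichlet integrals give the same amount. The counterterm in \eqref{ren} is radial, because $\log|d\vartheta/dz|+\log|z|\to0$ at infinity.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{Sfinal}

\emph{Soft edges.} We use two known expansions with $f=0$. For $Q=|z|^2$ we have $Z_N=\prod_{j<N}\pi j!\,N^{-j-1}$, and the asymptotics of the Barnes $G$-function give
\[
\log Z_N=-\tfrac34N^2-\tfrac N2\log\tfrac N{2\pi^3}-\tfrac1{12}\log N+\zeta'(-1)+O(N^{-2}).
\]
Next let $Q$ be smooth and radial, with $r\partial_rQ$ increasing and $\liminf_{r\to\infty}Q/(2\log r)>1$. Suppose that the droplet is an annulus $r_0\le|z|\le r_1$ on which $\rho>0$. Then \cite[Theorem 1.1]{BKS23} states, in our normalisation, that
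\begin{align*}
\log Z_N={}&-N^2I-\frac N2\int_S\rho\log\frac{N\rho}{2\pi^2}-\Big[\frac{\log(r^2\rho)}{12}+\frac{r\partial_r\rho}{16\rho}\Big]_{r_0}^{r_1}\\
&+\frac1{24}\int_{r_0}^{r_1}\Big(\frac{\partial_r\rho}\rho\Big)^2r\,dr+O(1/N).
\end{align*}
Both expansions agree with $\cP_N$.

Write $e_N(\pm,c)$ for soft data with $f_1=0$. The first example has $c=2$. In the second, the two values of $c$ can be prescribed freely. By \eqref{add},
\[
C_N+e_N(+,2)\approx0,\qquad C_N+e_N(+,c)+e_N(-,c')\approx0\quad\text{for all }c,c'>0 .
\]
Hence $e_N(-,c')\approx0$ and $C_N+e_N(+,c)\approx0$. So the theorem holds if all edges are soft and $f=0$.

In a standard configuration, $f$ vanishes on $\partial S$. If all edges are soft, $t\mapsto tf$ is then a family of the first kind. By Propositions \ref{invar} and \ref{deform}, the theorem holds whenever all edges are soft.

\emph{Walls.} Given wall data $\fd$, take a rotationally invariant configuration having a standard curve with these data. Let it be a disk if $\varsigma=1$, and an annulus with a soft outer edge if $\varsigma=-1$. Remove the wall and continue \eqref{std} to negative $y$. This produces a soft edge at $y=-m/c$, and the theorem holds for the new configuration.

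In both configurations the monomials are orthogonal. Near the curve, their squared norms have integrands proportional to $e^{-2ky-Ncy^2}$, where
\[
k=k_F-\tfrac12,\ k_F-\tfrac32,\dots,\qquad k_F=Nm+a,\qquad a=\frac{\varsigma-f_1}2=\frac1{4\pi}\oint(\partial_nf+\kappa)\,ds .
\]
The wall multiplies each squared norm by $\frac12\erfc(k/\sqrt{Nc})$, up to an exponentially small relative error. Since $\Phi'''$ is integrable, the midpoint Euler--Maclaurin formula gives, with $\xi=k_F/\sqrt{Nc}$,
\begin{equation}\label{wall}
\log\frac{Z_N^{\rm wall}}{Z_N^{\rm soft}}=\sqrt{Nc}\int_{-\infty}^\xi\Phi(x)\,dx-\frac{\Phi'(\xi)}{24\sqrt{Nc}}+O(1/N).
\end{equation}
A sum of the same form is evaluated in \cite[Appendix D]{SF26}.

For a critical wall, \eqref{wall} equals $-\gamma^{\rm in}\sqrt{2Nc}-a\log2+O(N^{-1/2})$. The explicit part is exactly $\cP_N^{\rm wall}-\cP_N^{\rm soft}$.

For a hard wall, use $\Phi(x)=-x^2-\log(2\sqrt\pi x)-\frac1{2x^2}+O(x^{-4})$, and note that $\tau=\log(2m\sqrt{\pi N/c})$. Then \eqref{wall} equals
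\begin{multline*}
-\frac{N^2m^3}{3c}-N\Big(\frac{am^2}c+m(\tau-1)\Big)-(\gamma^{\rm in}+\gamma^{\rm out})\sqrt{2Nc}\\
-a\tau+\frac c{2m}-\frac mc\Big(a^2-\frac1{12}\Big)+O(1/N).
\end{multline*}
We compare this with $\cP_N^{\rm wall}-\cP_N^{\rm soft}$. On the strip $-m/c<y<0$ we have $\partial_y\sigma=\varsigma$ and $\partial_y\varphi=-2a$. The six terms are accounted for as follows.
\begin{itemize}
\item The change in $I$ is $\frac c2\int_0^{m/c}(2my-cy^2)\,dy=\frac{m^3}{3c}$, which gives the first.
\item The terms of order $N$ in \eqref{P} give the second, as the mass $m$ moves from the strip to $y=0$.
\item The next three are the terms of \eqref{P} containing $\gamma_i$, $\tau(\partial_nf+\kappa)$ and $\rho/\nu$.
\item The Dirichlet integrals over the strip give the last.
\end{itemize}
The changes in $\mathcal G$ and in $-\frac1{12\pi}\oint\kappa\sigma\,ds$ cancel each other, and no other term changes. So the theorem holds for the configuration with the wall.

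\emph{Conclusion.} For data of every type we now have a disk, if $\varsigma=1$, or an annulus with a soft outer edge, if $\varsigma=-1$, for which the theorem holds. By \eqref{add}, $C_N+e_N(\fd)\approx0$ for all outer data, and hence $e_N(\fd)\approx0$ for all inner data. Every configuration has exactly one outer curve, so \eqref{add} gives $\log Z_N\approx\cP_N$. As $\epsilon$ is arbitrary, Theorem \ref{main} follows. \qed

\section{Checks against known cases}\label{S6}

\subsection{The rotationally invariant cylinder}

For radial data, all terms containing $\Lambda$ vanish. Corollary \ref{fluct} then reduces to the overlapping case of \cite[Theorem 1]{SF26}. With $f=-\log|z|$, the $\sqrt N$ and constant terms of \eqref{P} reduce to those of \cite[Theorem 2]{SF26}. To see this, one uses the identities $\tilde\alpha^{\rm in}=\frac12\log2-2\beta^{\rm in}$ and $\tilde\alpha^{\rm out}=2\beta^{\rm out}-\frac14\log\pi$ for the two further constants of that paper.

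For a constant background on the cylinder, the soft edge expansion is exact \cite[Proposition 1.1]{SF26}. Adding a critical wall, \eqref{wall} with $\xi=0$ produces a nonzero term of order $N^{-1/2}$. So the exponent $\frac12$ in Theorem \ref{main} cannot be improved in general.

\subsection{The elliptic Ginibre ensemble}

Let $Q=(|z|^2-t\re z^2)/(1-t^2)$ with $0\le t<1$, and let $f=0$. The norms of the Hermite polynomials show that $Z_N$ is $(1-t^2)^{N/2}$ times its value at $t=0$. So the constant term must not depend on $t$.

The droplet is an ellipse, with $\rho=1/(\pi(1-t^2))$ and $z=\zeta_0^{-1}+t\zeta_0$. This gives
\[
-\frac1{12\pi}\oint\kappa\sigma\,ds=-\frac1{12}\log N+\frac1{12}\log(1-t^2),\qquad \mathcal G_0=-\frac1{12}\log(1-t^2).
\]
The dependence on $t$ cancels, as required.

\end{document}
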